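# Steady plane Navier–Stokes flows at rest at infinity: large data with one axis of symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the stationary Navier–Stokes problem in a plane exterior domain, or in the whole plane, with zero velocity at infinity, for data symmetric about one line. No smallness is assumed. The boundary velocity, the fluxes through obstacles on the line, and the net force may all be arbitrarily large. In particular, the nonlinear problem is solvable when the net force is nonzero and the Stokes paradox rules out a solution of the linear problem.

## 1. Introduction

Let $\Omega=\mathbb R^2\setminus(\overline{O_1}\cup\dots\cup\overline{O_n})$, where the $O_j$ are bounded, simply connected Lipschitz domains with disjoint closures. We allow $n=0$. Consider
$$-\Delta w+(w\cdot\nabla)w+\nabla p=f,\quad \operatorname{div}w=0\ \text{ in }\Omega,\qquad w=a\ \text{ on }\partial\Omega, \tag{1.1}$$
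$$w(z)\to0\quad\text{as }|z|\to\infty. \tag{1.2}$$
A weak solution of (1.1) with $\nabla w\in L^2(\Omega)$ is called a *D-solution*. In two dimensions the Dirichlet integral does not control the value at infinity. Whether a prescribed value can be attained has been a central question since Leray [20], and it belongs to the second of Yudovich's eleven problems [26]. It is also the motivation for the work of Li and Pan [22], which was our starting point.

### Previous results

- **D-solutions with an unidentified limit.** These exist when each flux vanishes [20], when the total flux vanishes [17], for arbitrary fluxes under one axis of symmetry [15], and in the whole plane [10]. Building on [9, 1], Korobkov, Pileckas and Russo [16] proved that every D-solution tends to *some* constant vector. For one axis of symmetry, Korobkov and Ren [19] obtained further estimates, but the limit remained undetermined.
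- **Large data with (1.2).** Existence is known for two perpendicular axes of symmetry (Galdi [7], Pileckas and Russo [23]) and for central symmetry (Russo [24]). In these classes the only admissible constant vector is zero. Guillod, Korobkov and Ren [10] proved existence in the whole plane when $\int f=0$. Removing that restriction is part of what they call the key open problem.
- **Perturbative results.** Solutions of (1.1)–(1.2) have been constructed near explicit flows of size $1/|z|$ in [14, 13, 12, 21], and [22] treats a three-dimensional axisymmetric analogue. For a nonzero limit in perturbative regimes, see [5, 18, 10].

The solutions of (1.1)–(1.2) in these works all have zero net force. For nonzero net force, Guillod and Wittwer [11] gave formal and numerical evidence for a jet-like solution.

### The result

Write $z=(x,y)$. A vector field $w=(u,v)$ is *symmetric* if $u$ is even and $v$ is odd in $y$. "The axis" means $\{y=0\}$.

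**Theorem.** *Let $\Omega$ be symmetric about the axis. Let $a\in H^{1/2}(\partial\Omega)$ and $f\in H^{-1}(\mathbb R^2)$ be symmetric, with $f$ compactly supported. If an obstacle $O_j$ does not meet the axis, assume that the flux of $a$ through $\partial O_j$ is zero. Then (1.1) has a symmetric D-solution that tends to zero uniformly as $|z|\to\infty$.*

For a single obstacle, or for the whole plane, there is no flux condition at all. Symmetry does not determine the limit here, because every horizontal constant vector is symmetric. To our knowledge the theorem is new even for small data.

The theorem has no linear counterpart. Take $\Omega=\mathbb R^2$ and $\mathcal F=\langle f,e_1\rangle\ne0$. Test (1.1) with a solenoidal field that equals $e_1$ for $|z|<R$, vanishes for $|z|>2R$, and has gradient $O(1/R)$. This gives
$$|\mathcal F|\le C\|\nabla w\|_{L^2(R<|z|<2R)}+\frac CR\int_{R<|z|<2R}|w|^2 .$$
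For the Stokes system the last term is absent, so there is no D-solution. Our solution exists, and it cannot be $o(|z|^{-1/2})$.

We do not treat data without symmetry or a nonzero velocity at infinity. We also do not claim that our solution is the one produced by Leray's invading domains.

### Method

We add a friction term $\varepsilon w$ and let $\varepsilon\to0$. Suppose the limit has nonzero velocity at infinity. Then the approximations are close to a uniform stream up to a first scale $L\to\infty$. We reach a contradiction in three steps.

1. Energy must flow outwards through the wake. This gives the vorticity one sign in the upper half-plane beyond the scale $L$, up to an error $o(1/L)$ (§4).
2. At the scale $L$ the flow converges to a nonconstant Euler flow. An argument of Prandtl–Batchelor type [2] shows that its velocity at infinity is reversed (§5).
3. In a reversed stream, vorticity of that sign carries no energy outwards. Hence no dissipation is available to bring the stream to rest (§6).

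Blowing down to an Euler flow was used in [18, 10]. Carrying flux along the axis is Fujita's "virtual drain" [6]; see also [3]. Proposition 2.2(iii) is an analogue of the basic velocity estimate of [10]. Vorticity estimates weighted by the stream function appear in [19].

### Notation and quoted results

Let $r,\theta$ be polar coordinates, $H=\{y>0\}$, $B_R=\{r<R\}$, $A_R=\{R<r<2R\}$ and $t^\pm=\max(\pm t,0)$. Put
$$w^\perp=(-v,u),\qquad \omega=\operatorname{curl}w=v_x-u_y,\qquad \operatorname{rot}\psi=(\psi_y,-\psi_x).$$
Then $(w\cdot\nabla)w=\nabla|w|^2/2+\omega w^\perp$. Fix a smooth, radially nonincreasing cutoff $\chi$ with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$, and set $\chi_R=\chi(\cdot/R)$. Constants $C$ never depend on $\varepsilon$.

Besides standard elliptic and parabolic theory and the div–curl lemma, we use three results.

**(A)** [16] A D-solution of the unforced equations outside a disc converges uniformly to a constant vector at infinity.

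**(B)** (Wente's inequality [25, 4].) If $\nabla V\in L^2(\mathbb R^2)$, there is a continuous $\Pi$ tending to zero at infinity with $\Delta\Pi=2\det\nabla V$ and $\|\Pi\|_\infty+\|\nabla\Pi\|_2\le C\|\nabla V\|_2^2$.

**(C)** (Hopf's extension [8, §§IX.4, X.4].) A field in $H^{1/2}(\partial\Omega)$ with zero flux through every $\partial O_j$ is the trace of a solenoidal $b^0\in H^1(\Omega)$ of bounded support such that $\||b^0||V|\|_2\le\frac14\|\nabla V\|_2$ for all $V\in H^1_0(\Omega)$.

## 2. The damped problem

### A drain along the axis

Let $0<\delta\le1$. Since $\int_0^1dt/t=\infty$, there is a smooth odd $g:\mathbb R\to[-\pi,\pi]$ with $g=\pi$ on $[1,\infty)$ and $|tg'(t)|\le\delta$. On $\overline H\setminus\{0\}$ define
$$\vartheta=g(y/\sqrt x)\ \text{ for }x>0,\qquad \vartheta=\pi\ \text{ for }x\le0 .$$
This function is smooth and equals $\theta$ on the axis. Its gradient is supported in $\mathcal P=\{y^2\le x\}$, where
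$$|\vartheta_x|\le\delta/x,\qquad|\vartheta_y|\le\delta/y,\qquad |\nabla^k\vartheta|\le C_\delta\, r^{-k/2}\quad(k=1,2;\ r\ge1). \tag{2.1}$$

**Lemma 2.1.** *If $V$ is symmetric and $R\ge10$, then, with an absolute constant $C$,*
$$\int_{H\setminus B_R}|V\cdot\nabla\vartheta|^2\le C\delta^2Q,\qquad Q=\int_{r>R/2}|\nabla V|^2+R^{-2}\int_{A_R}|V|^2 .$$

*Proof.* On $\mathcal P\setminus B_R$ we have $x>R/2$. Since $V_2=0$ on the axis, Hardy's inequality on vertical lines bounds the term $V_2\vartheta_y$.

For $\rho=2^jR$, the Poincaré and Sobolev inequalities on successive annuli give $\|V\|_{L^4(A_\rho)}^2\le C\rho(1+j)Q$. As $|\mathcal P\cap A_\rho|\le C\rho^{3/2}$, we get
$$\int_{\mathcal P\cap A_\rho}|V|^2x^{-2}\le C\rho^{-1/4}(1+j)Q .$$
Summing over $j$ bounds the term $V_1\vartheta_x$. ∎

### Existence and uniform bounds

Let $2\pi\kappa_j$ be the flux of $a$ out of $O_j$, and let $\kappa=\sum\kappa_j$. If some obstacle meets the axis, put the origin inside it; otherwise $\kappa=0$. Set
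$$\sigma=\kappa z/|z|^2=\kappa\operatorname{rot}\theta .$$
Fix $R_0\ge10$ so that $B_{R_0/4}$ contains the obstacles and the support of $f$. Consider
$$-\Delta w+(w\cdot\nabla)w+\nabla p+\varepsilon(w-\sigma)=f,\quad\operatorname{div}w=0,\quad w|_{\partial\Omega}=a. \tag{2.2}$$
The vorticity of a symmetric solution vanishes on the axis and satisfies
$$-\Delta\omega+w\cdot\nabla\omega+\varepsilon\omega=0\qquad(r>R_0/4). \tag{2.3}$$
Define
$$E(R)=\int_{r>R}\big(|\nabla w|^2+\varepsilon|w-\sigma|^2\big),\qquad U(R)^2=R^{-2}\int_{A_R}|w|^2 .$$

**Proposition 2.2.** *For small $\varepsilon>0$, (2.2) has a symmetric solution with the following properties.*

(i) $\|w\|^2_{H^1(\Omega\cap B_{2R_0})}+\int_\Omega(|\nabla w|^2+\varepsilon|w-\sigma|^2)\le C$.

(ii) *$w-\sigma\in H^k(\{r>R_0/2\})$ for all $k$, with norms that may depend on $\varepsilon$. In particular, $w$ and $\omega$ tend to zero at infinity.*

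(iii) *$U(R)^2\le C\big(E(R/2)+E(R/2)^{1/2}+\varepsilon^2\big)$ for $R_0\le R\le1/(2\varepsilon)$.*

(iv) *$|w|+|p|\le C$ for $r\ge R_0$, with $p$ suitably normalized.*

*Proof.* **Construction and (ii).** Write $\|V\|_\varepsilon^2=\|\nabla V\|_2^2+\varepsilon\|V\|_2^2$. In each obstacle that meets the axis, choose a point $z_j$ of the axis. In $H$ put
$$\Theta=\chi_{1/\varepsilon}\sum_j\kappa_j\vartheta(\cdot-z_j)+(1-\chi_{1/\varepsilon})\kappa\theta ,$$
and extend $b^1=\operatorname{rot}\Theta$ symmetrically. This field is smooth and solenoidal away from the $z_j$. It has the same fluxes as $a$, and it is independent of $\varepsilon$ near $\partial\Omega$.

Apply (C) to $a-b^1$, symmetrize the resulting field $b^0$, and set $b=b^0+b^1$. If $n=0$, set $b=0$.

In $H$ we have $(b^1)^\perp=\chi_{1/\varepsilon}\sum\kappa_j\nabla\vartheta(\cdot-z_j)+O(\varepsilon)$. Let $V\in H^1_0(\Omega)$ be symmetric. Use Lemma 2.1 far from $z_j$, and use (2.1) with the Hardy and Poincaré inequalities in the remaining bounded part of $\Omega$. This gives
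$$\|b^\perp\cdot V\|_2\le\big(\tfrac14+C\delta+C\sqrt\varepsilon\big)\|V\|_\varepsilon\le\tfrac12\|V\|_\varepsilon ,$$
once $\delta$ is fixed small and $\varepsilon$ is small. By (2.1), $\|\nabla b\|_2^2+\varepsilon\|b-\sigma\|_2^2\le C$.

Seek $w=b+V$ and test (2.2) with $V$. The nonlinear term equals $\int\omega\,b^\perp\cdot V$, and $\|\omega\|_2\le\|\nabla V\|_2+C$. Hence
$$\|V\|_\varepsilon^2\le C+C|\langle f,V\rangle| . \tag{2.4}$$
For fixed $\varepsilon$ this is an a priori bound in $H^1$. The Galerkin method with symmetric, solenoidal, compactly supported fields therefore gives a solution satisfying (2.4). Test fields of the opposite parity contribute zero.

The field $w-\sigma\in H^1$ solves a Stokes system with right side $-\omega w^\perp-\varepsilon(w-\sigma)$ for $r>R_0/4$. Interior estimates on unit discs, summed over a covering, give (ii).

**Proof of (iii).** Write $E=E(R/2)$. Take $\delta=1$ in the definition of $\vartheta$, and put
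$$\xi=\chi_{1/\varepsilon}-\chi_R,\qquad\varphi=\xi(\vartheta-\theta).$$
Since $\varphi$ vanishes on the axis, (2.3) gives $\int_H\omega(\Delta\varphi+w\cdot\nabla\varphi-\varepsilon\varphi)=0$. We have
$$\|\Delta\varphi\|_2+\varepsilon\|\varphi\|_2\le C,\qquad\|w\cdot\nabla\xi\|_2\le CU(R)+CU(1/\varepsilon),\qquad U(1/\varepsilon)^2\le2\varepsilon E+C\varepsilon^2 .$$
With Lemma 2.1 and symmetry, these imply
$$\Big|\int_{\mathbb R^2}\xi\,\omega\,w\cdot\nabla\theta\Big|\le C\sqrt E\,\big(1+\sqrt E+U(R)\big). \tag{2.5}$$
Every solenoidal field satisfies
$$\tfrac12\partial_r|w|^2-r\omega\,w\cdot\nabla\theta=r^{-1}(v\,\partial_\theta u-u\,\partial_\theta v).$$
Multiply this by $\xi$ and integrate with respect to $dr\,d\theta$. By Wirtinger's inequality, the right side contributes at most $E$ in absolute value.

After integration by parts, the first term is a difference of weighted means of $|w|^2$ over $A_{1/\varepsilon}$ and $A_R$. By Poincaré's inequality, $U(R)^2$ is at most $C$ times the latter mean, plus $CE$. So (2.5) yields
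$$U(R)^2\le C\big(E+\sqrt E+\varepsilon^2+\sqrt E\,U(R)\big),$$
which proves (iii).

**Proof of (i).** If $n\ge1$, Poincaré's inequality gives $\|V\|_{H^1(B_{2R_0})}\le C\|V\|_\varepsilon$. If $n=0$, then $V=w$, and (iii) gives
$$\|V\|_{H^1(B_{2R_0})}\le C\big(\|\nabla w\|_2+U(R_0)\big)\le C(1+\|V\|_\varepsilon).$$
In both cases (2.4) implies $\|V\|_\varepsilon\le C$, and (i) follows.

**Proof of (iv).** By (i) and interior regularity, $w$ and a normalized $p$ are uniformly bounded on the circle $r=R_0$. Outside this circle, $\Delta p=2\det\nabla w$. Let $\Pi$ be given by (B) for the field $(1-\chi_{R_0/2})w$. Then $p-\Pi$ is harmonic for $r>R_0$, and it has finite Dirichlet integral by (ii). It is therefore bounded by its values on $r=R_0$. Thus $|p|\le C$.

The function $\Phi=p+|w|^2/2-\varepsilon\kappa\log r$ satisfies
$$\Delta\Phi-w\cdot\nabla\Phi=\omega^2+\varepsilon|w|^2\ge0 .$$
By (i), $U(2^j/\varepsilon)\le C$ for $j\ge0$, and so each annulus $A_{2^j/\varepsilon}$ contains a centred circle on which $|w|\le C$. Apply the maximum principle to $\Phi$ between $r=R_0$ and the first of these circles, and between consecutive ones. On each such region the oscillation of $\varepsilon\log r$ is bounded. Hence $|w|\le C$. ∎

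## 3. The critical scale and the energy flux

From now on all limits are taken along a sequence $\varepsilon\to0$, and we pass to subsequences freely. The solutions $w=w_\varepsilon$ converge weakly in $H^1_{\rm loc}(\overline\Omega)$, and smoothly on compact subsets of $\{r\ge R_0\}$, to a symmetric D-solution $w_*$ of (1.1). By (A) and symmetry, $w_*\to\lambda e_1$ uniformly at infinity. **It remains to prove that $\lambda=0$.**

Suppose $\lambda\ne0$. The substitution
$$w\mapsto\lambda^{-1}w(\cdot/\lambda),\qquad p\mapsto\lambda^{-2}p(\cdot/\lambda),\qquad\varepsilon\mapsto\varepsilon/\lambda^2$$
preserves the form of the damped equations, the symmetry and $\sigma$. It changes Proposition 2.2 only by constants, and we shall use (iii) only when $R\to\infty$ and $\varepsilon R\to0$. So we may assume $\lambda=1$.

Enlarge $R_0$ so that $|w_*-e_1|\le\frac14$ for $r\ge R_0$. Let $L=L_\varepsilon>R_0$ be the first radius at which
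$$\max_{r=L}|w-e_1|=\tfrac12 . \tag{3.1}$$
It exists by (ii). Local convergence and (i) give
$$L\to\infty,\qquad\varepsilon L^2\le C,\qquad|w-e_1|\le\tfrac12\ \text{ for }R_0\le r\le L. \tag{3.2}$$

Let $G=H\setminus\overline{B_{R_0}}$. In $G$ write $w=\operatorname{rot}\psi$, with $\psi=0$ on the right half-axis. Then $-\Delta\psi=\omega$. The function $\tilde\psi=\psi-\kappa\theta$ vanishes on both half-axes, and $\operatorname{rot}\tilde\psi=w-\sigma$. By (iv) and (3.2),
$$|\psi|\le C(1+y)\ \text{ in }G,\qquad \tfrac12y-C\le\psi\le\tfrac32y+C\ \text{ in }G\cap B_L . \tag{3.3}$$
By (2.3) and (ii), the maximum principle holds on every open set $D\subset G$, bounded or not:
$$\sup_D\omega^\pm\le\sup_{\partial D}\omega^\pm . \tag{3.4}$$
In particular, $|\omega|\le C$ in $G$.

For continuous $k\ge0$ and $\rho\ge R_0$ we have
$$\int_{G\cap B_\rho}k(\psi)|w|^2\le C\rho\int_{\mathbb R}k . \tag{3.5}$$
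Indeed, if $k_1$ is a primitive of $k$ with $|k_1|\le\int k$, the left side is $\int\nabla k_1(\psi)\cdot\nabla\psi$. Integrate by parts, and use $|w|\le C$ and $\|\omega\|_2\le C$.

For a length $s$, introduce the *wake variables*
$$X=x/s,\qquad Y=\psi/\sqrt s .$$
Let $\mathcal L=\Delta+w\cdot\nabla$. Since $w\cdot\nabla\psi=0$, every smooth $h$ satisfies
$$\begin{aligned}\mathcal L[h(X,Y)]&=s^{-1}\mathcal Kh-s^{-1/2}\omega h_Y,\\ \mathcal Kh&:=uh_X+|w|^2h_{YY}-2s^{-1/2}vh_{XY}+s^{-1}h_{XX}.\end{aligned} \tag{3.6}$$

The next lemma expresses the dissipation outside a region as a flux through the wake.

**Lemma 3.1.** *Let $s\to\infty$ with $s\le L$. Let $\eta_0(X,Y)$ be a fixed smooth function with bounded derivatives, such that $0\le\eta_0\le1$ and $\eta_0=1$ near $(0,0)$. Put $h=Y\eta_0$.*

*Let $D$ be open, with $\overline{B_{R_0}}\subset D\subset B_{Cs}$. Suppose that the function $\eta=\mathbf 1_D\,\eta_0(X,Y)$ on $\overline G$ vanishes near $\partial D$, and that $|\psi|\le C\sqrt s$ on $S=\operatorname{supp}\nabla\eta$. Then*
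$$\int_G(1-\mathbf 1_Dh_Y)\,\omega^2+\varepsilon\int_G(1-\eta)|w-\sigma|^2=-s^{-1/2}\int_{G\cap D}\omega\,\mathcal Kh+o(1). \tag{3.7}$$

*Proof.* Let $\varphi\in C_c^\infty(\overline G)$ vanish near $r=R_0$. By (2.3),
$$\int_G\omega\,\mathcal L\varphi=\varepsilon\int_G\omega\varphi+\int_{\rm axis}\omega_y\varphi .$$
If $\varphi\ge0$, we also have
$$\int_G|\omega|\,\mathcal L\varphi\ge\varepsilon\int_G|\omega|\varphi+\int_{\rm axis}|\omega_y|\varphi .$$
To obtain this, test the subsolution $|\omega|$ with $\varphi\min(1,y/\tau)$ and let $\tau\to0$.

Put $\xi=\chi_R-\eta$ with $R$ large. Use $\varphi=\xi\psi$ in the identity and $\varphi=\xi$ in the inequality. As $\psi=\tilde\psi+\kappa\theta$, we get
$$\Big|\int_G\omega\,\mathcal L(\xi\psi)-\varepsilon\int_G\omega\xi\tilde\psi\Big|\le\pi|\kappa|\int_G|\omega||\mathcal L\xi| .$$
Here $\mathcal L\psi=-\omega$ and $\int\omega\xi\tilde\psi=\int\xi|\nabla\tilde\psi|^2+\int\tilde\psi\,\nabla\tilde\psi\cdot\nabla\xi$.

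Let $R\to\infty$ with $\varepsilon$ fixed. All terms containing derivatives of $\chi_R$ disappear. Indeed, $w$ is bounded, and by (ii) and Poincaré's inequality the $L^2(A_R\cap H)$ norms of $\omega$, $\nabla\tilde\psi$ and $\tilde\psi/R$ tend to zero. Since $\eta\psi=\sqrt s\,h$ in $D$, formula (3.6) now gives (3.7) with an error at most
$$\pi|\kappa|\int_S|\omega||\mathcal L\eta|+\varepsilon\int_S|\tilde\psi||\nabla\tilde\psi||\nabla\eta| .$$

Put $\varrho=|w|+s^{-1/2}$. On $S$ we have
$$|\mathcal L\eta|\le C(s^{-1}\varrho+s^{-1/2}|\omega|),\qquad|\tilde\psi||\nabla\tilde\psi||\nabla\eta|\le C\varrho .$$
By (3.5), $\|\varrho\|_{L^2(S)}\le Cs^{3/4}$. Also $|S|\le Cs^2$ and $\varepsilon\le Cs^{-2}$. By Cauchy–Schwarz the error is $O(s^{-1/4})$. ∎

## 4. Size and sign of the vorticity

Write $[z]=\max(|x|,y^2)$.

**Proposition 4.1.** *We have*
$$|\omega(z)|\le\frac C{[z]}+\frac CL\ \text{ in }G,\qquad\omega\ge-\frac{o(1)}L\ \text{ uniformly on }G\cap\{[z]\ge L/2\}.$$

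For $s\ge s_0:=R_0^2$ put
$$m^\pm(s)=\sup\{\omega^\pm(z):z\in H,\ [z]\ge s\},\qquad m=\max(m^+,m^-).$$
By (3.4) these suprema are attained on the curve $[z]=s$. The functions $m^\pm$ are continuous, nonincreasing and uniformly bounded.

**Lemma 4.2.** *There is an absolute constant $K\ge48$ with the following property. Let $s=s_\varepsilon\to\infty$ with $s\le L/K$. Let $\Lambda=\Lambda_\varepsilon\ge1$ satisfy $\rho\,m(\rho)\le\Lambda$ for $s_0\le\rho\le s$. Then $s\,m^-(s)/\Lambda\to0$. If $\Lambda\to\infty$, then also $s\,m^+(s)/\Lambda\to0$.*

*Proof of Proposition 4.1.* Let $\Lambda$ be the maximum of $\rho\,m(\rho)$ over $[s_0,L/K]$, attained at $s$. If $\Lambda\to\infty$ along a subsequence, then $s\to\infty$ and $s\,m(s)/\Lambda=1$. This contradicts the lemma. So $\Lambda$ is bounded, and the first assertion follows from the monotonicity of $m$. For the second, apply the lemma with $s=L/K$ and a constant $\Lambda$. ∎

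*Proof of Lemma 4.2.* We may assume that $s\,m^\pm(s)/\Lambda\to T^\pm\in[0,1]$.

In $G\cap B_L$ we have $\frac12\le u=\psi_y\le\frac32$. Hence $(X,Y)$ are coordinates there, with $dx\,dy=s^{3/2}u^{-1}dX\,dY$. We work on bounded subsets of the strip $|X|<K/2$. The axis is mapped into $\{|Y|\le Cs^{-1/2}\}$, and the half-circle $r=R_0$ shrinks to the origin.

Set $Z_\varepsilon=s\omega/\Lambda$, extended by zero below the image of $\partial G$. The hypothesis and (3.3) give
$$|Z_\varepsilon|\le C+\frac C{\max(|X|,Y^2)} . \tag{4.1}$$
With $\mathcal D=s^{-1/2}\partial_X-v\,\partial_Y$, equation (2.3) becomes
$$\int\Big(u^{-1}\mathcal DZ_\varepsilon\,\mathcal D\phi+u\,\partial_YZ_\varepsilon\,\phi_Y+\big(\partial_XZ_\varepsilon+\varepsilon su^{-1}Z_\varepsilon\big)\phi\Big)dX\,dY=0 \tag{4.2}$$
for compactly supported $\phi$ vanishing on and below the image of $\partial G$.

**Step 1: local estimates, uniform in $s$.** For $\ell\ge1$, the function $F=(Z_\varepsilon^\pm)^\ell$ is a subsolution of (4.2) with the friction term omitted. Let $\xi$ be a cutoff supported away from the origin, and put $I=\int F^2(\xi^2+|\nabla\xi|^2)$. Test with $F\xi^2\tau$, where
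$$\tau=\exp\big(-s(X-X_0)^+/8\big).$$
The transport term produces $\frac s{16}\int_{X>X_0}F^2\xi^2\tau$. The term in which $\mathcal D$ falls on $\tau$ is at most
$$\tfrac14\int u^{-1}|\mathcal DF|^2\xi^2\tau+\tfrac s{32}\int_{X>X_0}F^2\xi^2\tau .$$
Absorbing the terms with derivatives of $\xi$ by Young's inequality, we obtain
$$\int\big(|\mathcal DF|^2+F_Y^2\big)\xi^2\tau+s\int_{X>X_0}F^2\xi^2\tau\le CI . \tag{4.3}$$

Taking $X_0$ to the right of the support of $\xi$ gives $\int|(\xi F)_Y|^2\le CI$ and $\int|(\xi F)_X|^2\le CsI$. For arbitrary $X_0$, (4.3) then gives
$$\int(\xi F)^2(X_0,Y)\,dY\le2s\int_{X_0<X<X_0+1/s}(\xi F)^2+\frac2s\int|(\xi F)_X|^2\le CI .$$
The one-dimensional inequality $\|\phi\|_6^6\le\|\phi\|_2^4\|\phi'\|_2^2$, applied in $Y$, now yields $\|\xi F\|_{L^6}^2\le CI$. Moser iteration with $\ell=3^j$ gives
$$\sup_{\mathcal A}Z_\varepsilon^\pm\le C_1\|Z_\varepsilon^\pm\|_{L^2(\mathcal A')}, \tag{4.4}$$
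where $C_1$ is absolute and
$$\mathcal A=\{|X|\le1,|Y|\le2\}\setminus\{|X|<1,|Y|<\tfrac14\},$$
$$\mathcal A'=\{|X|<2,|Y|<3\}\setminus\{|X|\le\tfrac12,|Y|\le\tfrac18\}.$$
By (3.3), the curve $[z]=s$ is mapped into $\mathcal A$ for small $\varepsilon$. So the left side of (4.4) is at least $s\,m^\pm(s)/\Lambda$.

**Step 2: the limit equation.** By (4.1) and (4.3), $\partial_YZ_\varepsilon$ and $\mathcal DZ_\varepsilon$ are bounded in $L^2_{\rm loc}$ away from the origin. Let $Z$ be a weak limit of $Z_\varepsilon$.

On compact subsets of $\{Y>0\}$, (4.2) says that the field
$$\big(Z_\varepsilon-s^{-1/2}u^{-1}\mathcal DZ_\varepsilon,\ \ vu^{-1}\mathcal DZ_\varepsilon-u\,\partial_YZ_\varepsilon\big)$$
has divergence $-\varepsilon su^{-1}Z_\varepsilon$, which tends to zero. The field $(Z_\varepsilon,0)$ has curl bounded in $L^2$. By the div–curl lemma, $Z_\varepsilon^2\to Z^2$ in distributions. Together with (4.1), this shows that $Z_\varepsilon\to Z$ strongly in $L^2_{\rm loc}$ away from the origin. Hence (4.4) gives
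$$T^\pm\le C_1\|Z^\pm\|_{L^2(\mathcal A'\cap\{Y>0\})}. \tag{4.5}$$

Next we identify the coefficients. The functions $u(s\,\cdot)$ are bounded in $H^1_{\rm loc}(\mathbb R^2\setminus\{0\})$. By compactness of the trace, $u(sX,0)\to\alpha(X)\in[\frac12,\frac32]$ almost everywhere. Moreover, for $|x|>R_0$ and fixed $c$,
$$\int_0^{c\sqrt s}|w(x,y)-w(x,0)|^2dy\le c^2s\int_0^\infty|w_y|^2dy .$$
Integrate in $x$ and divide by $s^{3/2}$. It follows that $w\to(\alpha(X),0)$ locally in measure in the variables $(X,Y)$, $Y>0$.

Passing to the limit in (4.2) gives $Z_X=\alpha Z_{YY}$ for $Y>0$. Away from the origin, $Z$ has zero trace on $Y=0$, because $Z_Y\in L^2_{\rm loc}$ there and $Z=0$ for $Y<0$.

Put $t=\int_0^X\alpha$, and replace $Z$ by its odd extension in $Y$. Then $Z$ solves the heat equation in $\{|t|<K/4\}\setminus\{(0,0)\}$. By (4.1), the integral of $|Z|$ over $\{|t|<\rho^2,|Y|<\rho\}$ is $O(\rho)$. Testing with parabolically rescaled functions shows that $(\partial_t-\partial_Y^2)Z$ is a linear combination of the Dirac mass $\delta_0$ and $\partial_Y\delta_0$. Oddness excludes $\delta_0$. Thus
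$$Z=-2M\,\partial_Y\Gamma+Z_0 . \tag{4.6}$$
Here $M\in\mathbb R$, $\Gamma$ is the heat kernel (zero for $t\le0$), and $Z_0$ is a bounded odd solution of the heat equation in the whole strip.

**Step 3: the sign of $M$.** Choose $\eta_0$ supported in $[-1,1]^2$, equal to one near the origin, even in $Y$ and nonincreasing in $|Y|$, with $0\le\eta_0\le1$. Put $h=Y\eta_0$. By (4.6),
$$M=-\int_{Y>0}Z(h_X+\alpha h_{YY})\,dX\,dY .$$
Lemma 3.1 applies with $D=B_{2s}$. The right side of (3.7) equals
$$-\Lambda\int Z_\varepsilon u^{-1}\mathcal Kh\,dX\,dY+o(1)=\Lambda\,(M+o(1)).$$
The left side lies in $[0,C]$, since $-C\le h_Y\le1$. Therefore $M\ge0$, and $M=0$ if $\Lambda\to\infty$.

**Step 4: absorption.** The time $t_0=-K/8$ corresponds to a value $X\le-1$. At that time, $Z_0=Z\in[-T^-,T^+]$ for $Y>0$. Comparison on the half-line gives, for $t>t_0$ and $Y>0$,
$$Z_0^\pm\le T^\pm\operatorname{erf}\Big(\frac Y{2\sqrt{t-t_0}}\Big).$$
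On $\mathcal A'$ we have $|t|\le3$ and $|Y|\le3$. So the right side is at most $C_2K^{-1/2}T^\pm$ there, with $C_2$ absolute.

Since $M\ge0$ and $-\partial_Y\Gamma\ge0$ for $Y>0$, we have $Z^-\le Z_0^-$ for $Y>0$. Now (4.5) gives $T^-\le C_3K^{-1/2}T^-$ with $C_3$ absolute. Fix $K>\max(48,C_3^2)$. Then $T^-=0$.

If $\Lambda\to\infty$, then $Z=Z_0$, and the same argument gives $T^+=0$. ∎

## 5. The Euler limit reverses the stream

Rescale by $L$:
$$W_\varepsilon(z)=w(Lz),\quad P_\varepsilon(z)=p(Lz),\quad\Psi_\varepsilon(z)=L^{-1}\psi(Lz),\quad\zeta_\varepsilon(z)=L\omega(Lz).$$
Since $[z]\ge r/2$ in $G$, Proposition 4.1 gives $|\zeta_\varepsilon|\le C(1+1/r)$. By elliptic estimates, $W_\varepsilon\to W$ locally uniformly in $\mathbb R^2\setminus\{0\}$, and $\Psi_\varepsilon\to\Psi$ locally uniformly in $\overline H\setminus\{0\}$. Also $P_\varepsilon\to P$ weak-$*$.

The limits $W$ and $P$ are bounded and $\nabla W\in L^2$, so the origin is removable. Since $\varepsilon L\to0$, we obtain
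$$(W\cdot\nabla)W+\nabla P=0,\qquad\operatorname{div}W=0\quad\text{in }\mathbb R^2 .$$
Moreover, $W=\operatorname{rot}\Psi$ and $\Psi=0$ on the axis. By Proposition 4.1,
$$0\le\zeta:=\operatorname{curl}W=-\Delta\Psi\le C\quad\text{in }H. \tag{5.1}$$
In particular, $W$ is uniformly continuous on $\mathbb R^2$.

Let a bar denote the mean over a centred circle. Incompressibility gives
$$\bar u'(r)=-\frac1{2\pi}\int_0^{2\pi}\omega\sin\theta\,d\theta . \tag{5.2}$$
Since $\int_{A_R}[z]^{-1}\le C\sqrt R$, Proposition 4.1 implies
$$|\bar u(\tau L)-\bar u(\rho)|\le C\rho^{-1/2}+C\tau\qquad(R_0\le\rho\le\tau L).$$
Let $\varepsilon\to0$, then $\rho\to\infty$ and $\tau\to0$. This gives $W(0)=e_1$. By (3.1), $W$ is not constant. Liouville's theorem therefore shows that
$$\zeta\not\equiv0 . \tag{5.3}$$

By (5.1), and (5.2) applied to $W$, the mean $\overline{W_1}(r)$ decreases to a finite limit $\mu$. Since $\nabla W\in L^2$,
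$$\rho^{-2}\int_{A_\rho}|W-\mu e_1|^2\to0\qquad(\rho\to\infty). \tag{5.4}$$
For the same reason, there are radii $R_j\to\infty$ such that $W\to\mu e_1$ uniformly on the circles $r=R_j$. Integrating along these circles from the nearest point of the axis gives
$$|\Psi-\mu y|\le\delta_j\,y\quad\text{on }H\cap\{r=R_j\},\qquad\delta_j\to0 . \tag{5.5}$$

**Lemma 5.1.** *For each $c>0$, $\ \int_{\{\Psi_\varepsilon>c\}}|W_\varepsilon\cdot\nabla\zeta_\varepsilon|^2\to0$.*

*Proof.* By (3.3), for small $\varepsilon$ the set $\{\Psi_\varepsilon>c/4\}$ lies in $\{y\ge c'\}$ for some fixed $c'>0$. There $|\zeta_\varepsilon|\le C$, and
$$W_\varepsilon\cdot\nabla\zeta_\varepsilon=L^{-1}\Delta\zeta_\varepsilon-\varepsilon L\zeta_\varepsilon . \tag{5.6}$$
Let $k_1$ increase smoothly from 0 to 1 on $[c/4,c/2]$, and let $k_2$ do so on $[c/2,c]$. The fields $k_i(\Psi_\varepsilon)W_\varepsilon$ are solenoidal. Proposition 2.2(ii) justifies the integrations by parts below.

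Multiply (5.6) by $Lk_1(\Psi_\varepsilon)\zeta_\varepsilon$. The transport term integrates to zero, so
$$\int k_1|\nabla\zeta_\varepsilon|^2\le\tfrac12\int\zeta_\varepsilon^2\big(k_1''|W_\varepsilon|^2-k_1'\zeta_\varepsilon\big)\le C_c .$$
Next multiply (5.6) by $V\cdot\nabla\zeta_\varepsilon$, where $V=k_2(\Psi_\varepsilon)W_\varepsilon$. The friction term integrates to zero, so
$$\int k_2|W_\varepsilon\cdot\nabla\zeta_\varepsilon|^2=-L^{-1}\sum_{i,j}\int\partial_iV_j\,\partial_i\zeta_\varepsilon\,\partial_j\zeta_\varepsilon\le C_c\Big(L^{-1}+\sup_{y\ge c'L}|\nabla w|\Big).$$

For $y\ge c'L/4$ we have $|\omega|\le C/L$. The interior gradient estimate for (2.3) then gives $|\Delta w|=|\nabla\omega|\le C/L$ for $y\ge c'L/2$. Since $|w|\le C$, the gradient estimate for Poisson's equation on discs of radius $\sqrt L$ gives $|\nabla w|\le CL^{-1/2}$ for $y\ge c'L$. ∎

**Proposition 5.2.** $\mu<0$.

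*Proof.* Suppose $\mu\ge0$. The function $\Psi$ is superharmonic in $H$ and not identically zero. By (5.5) and the minimum principle, $\Psi>0$ in $H$.

Fix $z_0=(x_0,y_0)\in H$. Comparison with the Green function of $H$ gives $\beta>0$ such that $\Psi(x_0,y)\ge\beta/y$ for $y\ge y_0$.

Let $0<c_0<c_1:=\beta/(4y_0)$. For small $\varepsilon$ and every $c\in[c_0,c_1]$, the segment from $z_0$ to $(x_0,\beta/(2c))$ lies in $\{\Psi_\varepsilon>c\}$. So the component $D$ of this set that contains $z_0$ has diameter at least $\beta/(4c)$.

Let $c$ be a regular value of $\Psi_\varepsilon$; almost every value is. Form $\widehat D$ by filling in each closed boundary curve of $D$ that does not surround $D$. By (3.3), $\widehat D$ lies in a half-plane $\{y\ge c'\}$ on which (5.6) holds. Each boundary curve $\mathcal C$ of $\widehat D$ lies in $\{\Psi_\varepsilon=c\}$, and it is either unbounded or surrounds $D$. Its length is therefore at least $\beta/(4c)$. Consequently,
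$$\sup_{\mathcal C}\zeta_\varepsilon^2\le\frac{4c}\beta\int_{\{\Psi_\varepsilon=c\}}\zeta_\varepsilon^2\,dl+2\int_{\{\Psi_\varepsilon=c\}}|\zeta_\varepsilon||\partial_l\zeta_\varepsilon|\,dl ,$$
where $l$ is arclength. By (3.4), the right side also bounds $\zeta_\varepsilon(z_0)^2$.

Divide by $c$ and integrate over $[c_0,c_1]$. Use the coarea formula and the identity $|W_\varepsilon||\partial_l\zeta_\varepsilon|=|W_\varepsilon\cdot\nabla\zeta_\varepsilon|$. Since $\|\zeta_\varepsilon\|_2+\|W_\varepsilon\|_\infty\le C$, we obtain
$$\zeta_\varepsilon(z_0)^2\log\frac{c_1}{c_0}\le\frac C\beta+\frac C{c_0}\|W_\varepsilon\cdot\nabla\zeta_\varepsilon\|_{L^2(\{\Psi_\varepsilon>c_0\})},$$
with $C$ independent of $c_0$. Let $\varepsilon\to0$, using Lemma 5.1, and then let $c_0\to0$. It follows that $\zeta_\varepsilon(z_0)\to0$.

As $z_0$ was arbitrary, dominated convergence gives $\zeta\equiv0$. This contradicts (5.3). ∎

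## 6. A reversed stream cannot come to rest

**Lemma 6.1.** *$W_1(x,0)\to\mu$ as $|x|\to\infty$.*

*Proof.* The bounded function $P$ satisfies $\Delta P=2\det\nabla W$. By (B) and Liouville's theorem, $P$ is continuous and has a limit at infinity.

Also $\partial_x(P+|W|^2/2)=\zeta W_2$, which tends to zero uniformly as $y\to0$. So $P+|W|^2/2$ is constant on the axis. Hence $|W_1(x,0)|$ has a limit as $|x|\to\infty$. Since $W_1(\pm R_j,0)\to\mu\ne0$ and $W$ is continuous, the lemma follows. ∎

By this lemma, uniform continuity and (5.5), we can fix $R=R_j\ge2$ and $d\in(0,1)$ such that
$$W_1\le\mu/2\ \text{ on }\Sigma=\{|x|\ge R-1,\ 0\le y\le d\},\qquad\Psi<0\ \text{ on }H\cap\{r=R\}. \tag{6.1}$$

**Proposition 6.2.** $\displaystyle\int_{r>(R+3)L}\big(\omega^2+\varepsilon|w-\sigma|^2\big)\to0$.

*Proof.* We use the wake variables with $s=L$, so that $Y=\sqrt L\,\Psi_\varepsilon$.

**The test function.** Fix $\delta\in(0,1)$. Consider the continuous piecewise linear function that vanishes for $Y\le-2-2/\delta$, has slope $-\delta$ on $[-2-2/\delta,-2]$, and equals $Y$ for $Y\ge-2$. Mollify it with an even kernel supported in $[-1,1]$. The result $q$ vanishes for large negative $Y$ and satisfies
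$$q(Y)=Y\ \ (Y\ge-1),\qquad Y\le q(Y)\le0\ \ (Y\le0),\qquad q'\le1,\qquad\int(q'')^-\le\delta .$$
Let $\gamma(X)$ be smooth and nonincreasing in $|X|$, with $\gamma=1$ for $|X|\le R$ and $\gamma=0$ for $|X|\ge R+1$. Set
$$\eta_0=\gamma(X)\,\frac{q(Y)}Y,\qquad h=\gamma q,\qquad D=L\big(B_R\cup\{|x|<R+2,\ |y|<d\}\big).$$

We check the hypotheses of Lemma 3.1. By (6.1), $Y\to-\infty$ uniformly on the circular and horizontal parts of $\partial D\cap H$. Near the vertical parts, $\gamma=0$. In $G\cap D\cap\{|X|\ge R\}$ we have $u\le\mu/4$ for small $\varepsilon$, and hence $\psi\le C$. So $|\psi|\le C_\delta\sqrt L$ on $\operatorname{supp}\nabla\eta$, and the lemma applies.

The last two terms of $\mathcal Kh$ are $O(L^{-1/2})$. They are supported on a set of area $O(L^{3/2})$ on which $|\omega|\le C/L$, so they contribute $o(1)$. Since $h_Y\le1$, (3.7) gives
$$\int_{G\cap\{r>(R+3)L\}}\big(\omega^2+\varepsilon|w-\sigma|^2\big)\le J_0+J_-+J_++o(1), \tag{6.2}$$
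where
$$J_0=-L^{-1/2}\int_{G\cap D}\omega|w|^2\gamma q'',\qquad J_\pm=-L^{-1/2}\int_{G\cap D\cap\{\pm X>R\}}\omega\,u\,\gamma'q .$$

**The term $J_0$.** Its integrand is supported in $\{\psi\le-\sqrt L\}$. By (3.3), this set lies in $\{[z]\ge L/2\}$ for small $\varepsilon$. There Proposition 4.1 gives
$$-L\omega\,q''\le C(q'')^-+o(1)|q''| .$$
By (3.5), $J_0\le CR\delta+o(1)$, with $C$ independent of $\delta$.

**The downstream term $J_-$.** On each bounded part of $\Sigma$ we have $W_{\varepsilon,1}\le\mu/4$ for small $\varepsilon$. So $(X,Y)$ are coordinates on the corresponding part of $L\Sigma$, and $Y\le CL^{-1/2}$ there. With $Z_\varepsilon=L\omega$,
$$J_\pm=\int_{\pm X>R}Z_\varepsilon\,\gamma'q\,dX\,dY,\qquad-o(1)\le Z_\varepsilon\le C .$$
For $X<-R$ we have $\gamma'\ge0$ and $q\le CL^{-1/2}$. Hence $J_-\le o(1)$.

**The upstream term $J_+$.** Recall that $\psi=0$ on the right half-axis. Let $Z$ be a local weak-$*$ limit of $Z_\varepsilon$ on $\{X>R,\ Y<0\}$. It is bounded.

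Test (2.3) in $L\Sigma$ with $\phi(X,Y)$, where $\phi$ is odd in $Y$ and compactly supported in $\{X>R\}$. By (3.6),
$$\int_{Y<0}Z_\varepsilon|u|^{-1}\big(\mathcal K\phi-\sqrt L\,\omega\phi_Y-\varepsilon L\phi\big)\,dX\,dY=0 .$$
Here $\sqrt L\,\omega\to0$, $\varepsilon L\to0$, and $w\to(W_1(X,0),0)$ uniformly on the support. In the limit,
$$\int_{Y<0}Z\big(-\phi_X+|W_1(X,0)|\,\phi_{YY}\big)\,dX\,dY=0 .$$
So the odd extension of $Z$ solves the heat equation in the time $t=-\int_R^X|W_1(\xi,0)|\,d\xi$. By (6.1), this time ranges over all of $(-\infty,0)$. A bounded ancient solution of the heat equation is constant, and an odd one is zero. Thus $J_+\to0$.

The upper limit of the left side of (6.2) is therefore at most $CR\delta$. Since $\delta$ is arbitrary, the proposition follows by symmetry. ∎

### End of the proof of the Theorem

Let $\rho\ge R+3$. Every field with $\nabla V\in L^2(\mathbb R^2)$ satisfies $\|\nabla V\|_2^2=\|\operatorname{curl}V\|_2^2+\|\operatorname{div}V\|_2^2$. Apply this to $V=(1-\chi_{\rho L})(w-\mu e_1)$. With Proposition 6.2, it gives
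$$\limsup_{\varepsilon\to0}E(2\rho L)\le e(\rho):=C\rho^{-2}\int_{A_\rho}|W-\mu e_1|^2 .$$
Since $\varepsilon L\to0$, Proposition 2.2(iii) applies at the radius $4\rho L$. Passing to the limit, we get
$$(4\rho)^{-2}\int_{A_{4\rho}}|W|^2\le C\big(e(\rho)+e(\rho)^{1/2}\big).$$
Let $\rho\to\infty$. By (5.4), the left side tends to $3\pi\mu^2$ and the right side tends to zero. So $\mu=0$, which contradicts Proposition 5.2.

The assumption $\lambda\ne0$ is therefore false. The D-solution $w_*$ tends to zero uniformly at infinity. ∎
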